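\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{algorithm,algorithmic}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\mainmatter
\title{Rounding-Based Approximation Algorithm for the $k$-Set Cover Problem: Beyond $H_k-O(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Rounding-Based Approximation Algorithm for the $k$-Set Cover Problem}
\institute{}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm for the $k$-Set Cover problem with approximation ratio $\ln k-\ln\ln\ln k+O(\ln\ln\ln\ln k)$. Earlier algorithms improve the greedy ratio $H_k$ by at most an additive constant. Our guarantee holds for arbitrary set costs and against the standard linear program, so it also improves Lov\'asz's bound on the integrality gap by an unbounded term. The algorithm rounds a fractional cover in small steps, buys a set whenever it holds too much uncovered weight, and re-optimizes twice near the end. We also show that the saving of $\ln\ln\ln k$ is asymptotically tight for local algorithms: our algorithm has a local implementation on unweighted instances of bounded frequency, and no local algorithm achieves the ratio $\ln k-\ln\ln\ln k-8$.
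\end{abstract}

\section{Introduction}

An instance of the $k$-Set Cover problem consists of a universe $U$ and a collection $\cS$ of subsets of $U$, none larger than $k$, that together cover $U$. Each set $S$ has a cost $c_S>0$, and we look for a cheapest subcollection that covers $U$. The problem is \emph{unweighted} if all costs are 1. Its standard linear program (LP) minimizes $\sum_S c_Sx_S$ over $x\ge 0$ with $\sum_{S\ni u}x_S\ge 1$ for all $u\in U$.

The greedy algorithm has approximation ratio $H_k=\ln k+O(1)$, even against the LP \cite{johnson,lovasz,chvatal}. Building on Feige's hardness result \cite{feige}, Trevisan \cite{trevisan} shows that some ratio $\ln k-O(\ln\ln k)$ is already hard to achieve. The question is therefore how much can be subtracted from $H_k$.

In the unweighted case, a long line of work obtains ratios $H_k-c$. Goldschmidt et al.\ \cite{gold} reach $c=\frac16$, Halld\'orsson \cite{hall} reaches $\frac13$, and Duh and F\"urer \cite{duh} reach $\frac12$. With set packing phases, Levin \cite{levin} obtains $0.5026$ and Athanassopoulos et al.\ \cite{ack} obtain $0.5902$. F\"urer and Yu \cite{fy} prove the ratio $H_k-0.6402+\Theta(\frac1k)$ and suggest that it might be the best possible. Stronger set packing algorithms have appeared since \cite{cygan,hm}. Their ratios are still $\Theta(\frac1k)$, and we know of no resulting bound below $H_k-O(1)$.

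Less is known with costs or against the LP. For arbitrary costs, Hassin and Levin \cite{hl} beat $H_k$ by a vanishing term, and Gupta, Lee and Li \cite{gll} improve the ratio to $H_k-\Omega(\frac{\log^2k}{k})$. The unweighted integrality gap is at most $H_k-\frac16$ by a result of Fujito and Okumura (see \cite{bh}), and it is at least $\ln k-12\ln\ln k$ for large $k$ \cite{mk}.

In this paper we show that the saving over $H_k$ tends to infinity. Our algorithm, Trimmed Rounding with Reweighting (TRR), has ratio $H_k-(1-o(1))\ln\ln\ln k$ for arbitrary costs and against the LP. Table 1 (Appendix Section 5) compares it with the earlier results.

The idea is as follows. If randomized rounding is stopped after time $\ln k-\ln\lambda$, a typical set still has about $\lambda$ uncovered elements. If the sets through an element fluctuate almost independently, some of them have many more, and these sets finish the cover cheaply. The general plan of rounding in small steps and tracking second moments comes from the semi-random method \cite{akpss}, which normally assumes that two elements share few sets. We have no such assumption. Instead we prove that either the surviving elements share few sets, or a change of the sampling rates yields the saving by itself.

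We also show that $\ln\ln\ln k$ is the correct saving for local algorithms. This proof follows the overlap gap method of Gamarnik and Sudan \cite{gs} and Rahman and Vir\'ag \cite{rv}, in the branching form of Huang and Sellke \cite{hs}. For general polynomial-time algorithms we do not close the gap to Trevisan's bound. Our result is also purely asymptotic: it needs very large $k$, and it does not improve the known ratios for small $k$.

Section 2 describes the algorithm and states the results. Section 3 studies the rounding process, and Section 4 derives the approximation ratio. The tightness result is proved in Appendix Section 7.

\section{Algorithm Description and the Main Theorem}

Let $x$ be an optimal LP solution and $X$ its cost. We call $x_S$ the \emph{value} of $S$, discard sets of value 0, and allow repeated sets. We may assume that
\begin{equation}\label{exact}
\sum_{S\ni u}x_S=1\qquad\text{for all }u\in U.
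\end{equation}
Indeed, put $\theta_u=1/\sum_{S\ni u}x_S$ and replace each $S$ by the pieces $\{u\in S:\theta_u\ge\theta\}$ for $0<\theta\le1$. A piece has cost $c_S$, and its value is $x_S$ times the length of the interval of $\theta$ that produces it. Buying a piece means buying $S$.

For a function $f$ on elements, write $f(A)=\sum_{u\in A}f(u)$. Define
\[
p_u=\min_{S\ni u}c_S,\qquad q_u=\sum_{S\ni u}c_Sx_S,\qquad y_{uv}=\sum_{S\ni u,v}x_S .
\]
Then $p_u\le q_u$ and $y_{uu}=1$. The analysis of the ratio uses the bound on the set sizes only through
\begin{equation}\label{avg}
\sum_u q_u=\sum_S c_Sx_S|S|\le kX .
\end{equation}

We first recall randomized rounding with alteration \cite{as,srin}. Let $A\subseteq U$ and $\zeta\ge0$. Buy each $S$ independently with probability $1-e^{-\zeta_S}$, and then buy a cheapest set for each element of $A$ that is still uncovered. The expected cost is at most
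\[
\Psi_A(\zeta)=\sum_Sc_S\zeta_S+\sum_{u\in A}p_u\exp\Big(-\sum_{S\ni u}\zeta_S\Big).
\]
The choice $A=U$, $\zeta=x\ln k$ gives the classical bound $(1+\ln k)X$.

Throughout, $k$ is sufficiently large, and $O(\cdot)$ hides absolute constants. We set
\begin{gather*}
n=\lceil\ln k\rceil,\quad b=\lceil\ln n\rceil,\quad g=\ln b,\quad L=b^3,\quad t^*=n-L,\quad \delta=n^{-1/2},\\
M=\lfloor b/g^4\rfloor,\quad \lambda=M/(400g),\quad a=1+\ln\lambda .
\end{gather*}
Thus $1<\lambda<b$ and $a\le g$.

\paragraph{Trimmed rounding.}
An element $u$ is \emph{regular} if $q_u\le bp_u$. Each element has a \emph{weight} $w(u)$, initially $q_ue^{-n}$ if $u$ is regular and 0 otherwise. The weight drops to 0 when $u$ is covered. To \emph{trim} means to inspect the sets one by one and to buy $S$ if $w(S)>c_S$ at that moment. After a trim,
\begin{equation}\label{barrier}
w(S)\le c_S\qquad\text{for all }S.
\end{equation}
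For $\gamma\in[0,2]^{\cS}$, put $\gamma(u)=\sum_{S\ni u}\gamma_Sx_S$. A \emph{round with speeds $\gamma$} has three steps. First, sample each $S$ independently with probability $1-e^{-\gamma_Sx_S}$ and buy the sampled sets. Second, multiply each $w(u)$ by $e^{\gamma(u)}$. Third, trim. We trim once before the first round, and $w_t$ denotes the weights after $t$ rounds.

\paragraph{Reweighting.}
Let $N_u(\theta)=\{v:y_{uv}\ge\theta\}$. The \emph{overlap} of $u$ at time $t$ and level $\theta$ is
\[
m_u(t,\theta)=\sum_{S\ni u}x_S\,\frac{w_t(S\cap N_u(\theta))}{c_S}.
\]
Let $R$ be the set of elements uncovered after $t^*$ rounds with all speeds 1. Put $r_u=q_ue^{-L}$ for $u\in R$ and $r_u=0$ otherwise, so that $w_{t^*}(u)=r_u$ for regular $u$. Call $u\in R$ \emph{easy} if it is not regular or if $m_u(t^*,\delta)\le1/M$. Let $\tau_u=L-\ln\lambda$ for easy $u$, and $\tau_u=L$ for the other $u\in R$. The speeds of the next $L$ rounds are chosen to minimize the convex function
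\[
\Phi(\gamma)=L\sum_Sc_Sx_S\gamma_S+\sum_{u\in R}r_u\exp\big(a(\tau_u-L\gamma(u))\big).
\]

\begin{algorithm}
\caption{Trimmed Rounding with Reweighting (TRR)}
\begin{algorithmic}
\STATE \COMMENT{\textbf{\emph{Phase 1}}}
\STATE Solve the LP, enforce (\ref{exact}), initialize the weights and trim.
\STATE Run $t^*$ rounds with all speeds 1. Let $R$ be the set of uncovered elements.
\STATE \COMMENT{\textbf{\emph{Phase 2}}}
\STATE Find $\gamma\in[0,2]^{\cS}$ that minimizes $\Phi$ up to an additive error $X$.
\STATE Run $L$ rounds with speeds $\gamma$. Let $R'$ be the set of uncovered elements.
\STATE \COMMENT{\textbf{\emph{Phase 3}}}
\STATE Find $\zeta\ge0$ that minimizes $\Psi_{R'}$ up to an additive error $X$.
\STATE Cover $R'$ by rounding $\zeta$ with alteration.
\end{algorithmic}
\end{algorithm}

The function $\Psi_{R'}$ is increasing in $\zeta_S$ once $\zeta_S>\ln k$. So both minimizations are convex programs over a box, and TRR runs in time polynomial in the input size, even when $k$ is part of the input.

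\begin{theorem}[Main]\label{main}
For all sufficiently large $k$ and arbitrary costs, TRR returns a cover of expected cost at most $\rho_kX$, where $X$ is the LP optimum and
\[
\rho_k=\ln k-\ln\ln\ln k+5\ln\ln\ln\ln k+O(1).
\]
\end{theorem}

\begin{remark}
Since $X$ is known, we can repeat TRR until the cost is at most $(\rho_k+1)X$. By Markov's inequality this takes $O(\ln k)$ runs in expectation.
\end{remark}

\begin{remark}
The integrality gap is at most $\rho_k$. Moreover, the proof bounds the cost for every $x$ that satisfies (\ref{exact}) and (\ref{avg}). For example, take a graph with $\nu$ vertices and minimum degree at least $k-1$. Let each vertex pick $k$ vertices of its closed neighborhood, and give value $\frac1k$ to the set of vertices that picked $v$, for each $v$. We get a dominating set of size at most $\rho_k\nu/k$, in place of the classical $(1+\ln k)\nu/k$ \cite{as}.
\end{remark}

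For the tightness result, consider unweighted instances in which each element lies in at most $d$ sets. Give every set and every element an independent uniform label from $[0,1]$. An algorithm is \emph{local} if it always returns a cover, and its decision on $S$ depends only on the isomorphism type of the labeled ball around $S$ in the incidence graph. The radius of the ball may be any function of $k$ and $d$. The ratio of the algorithm compares the expected size of its output with the optimum $\OPT$.

\begin{theorem}[Local Algorithms]\label{local}
Let $k$ be sufficiently large and $d\ge\ln^2k$. There is a local algorithm with ratio $\rho_k+O(1)$, and there is none with ratio $\ln k-\ln\ln\ln k-8$.
\end{theorem}

\section{The Trimmed Rounding Algorithm}

\subsection{Basic Estimates}

Put $\bar y_{uv}=\sum_{S\ni u,v}x_S/c_S$, so that $\bar y_{uv}\le y_{uv}/p_v$. For a round $j$ of Phase 1, let
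\[
\Delta_j(v)=w_{j-1}(v)\big(e\cdot\one[\text{no set containing $v$ is sampled in round $j$}]-1\big).
\]
These are martingale differences, and $w_j\le w_{j-1}+\Delta_j$. For each set $S$, define
\[
Q_S=\sum_{j=1}^{t^*}\frac{\Delta_j(S)}{c_S},\qquad
V_S=\sum_{j=1}^{t^*}\sum_Tx_T\Big(\frac{w_{j-1}(S\cap T)}{c_S}\Big)^2 .
\]

\begin{proposition}\label{trim}
The sets bought by trimming have expected total cost at most $X$.
\end{proposition}

\begin{proposition}\label{qv}
For every $S$, we have $\E V_S\le\E Q_S^2\le6$.
\end{proposition}

\begin{proposition}\label{bern}
Suppose the sets $T$ are sampled independently, with probabilities at most $\pi_T$. Let $W$ be a function of the sample that changes by at most $d_T$ when the status of $T$ is flipped. Then $\mathrm{Var}\,W\le\sum_T\pi_Td_T^2$. If $|\theta|d_T\le1$ for all $T$, then also
\[
\E e^{\theta(W-\E W)}\le\exp\Big(\theta^2\sum_T\pi_Td_T^2\Big).
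\]
\end{proposition}

\begin{proposition}\label{far}
For all $t$, $u$ and $\theta>0$,
\[
\sum_Tx_T\Big(\sum_{v\in T\setminus N_u(\theta)}\bar y_{uv}w_t(v)\Big)^2\le2b\theta .
\]
\end{proposition}

Propositions \ref{trim} to \ref{far} are proved in Appendix Section 6.

\subsection{Analysis of Phase 1}

In this subsection all random variables are determined by Phase 1. Let $\E_u$ denote expectation conditioned on the event that no set containing $u$ is sampled in Phase 1. This event has probability $e^{-t^*}$, and the other sets are sampled as before. Hence
\begin{equation}\label{plant}
\E[r_uY]\le q_ue^{-n}\,\E_uY\qquad\text{for all }Y\ge0.
\end{equation}
In particular, $\E\,r(R)\le X$ by (\ref{avg}).

Consider positive numbers $z_u$ for $u\in R$, which may depend on the whole outcome of Phase 1, and put $z_u=0$ outside $R$. Define
\[
D=\sum_Sx_S|z(S)-c_S|,\qquad K=\sum_{u\in R}\Big(z_u\ln\frac{z_u}{ar_u}-z_u+ar_u\Big)\ge0 .
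\]
Since $z(R)=\sum_Sx_Sz(S)$, we have $|z(R)-X|\le D$. The next proposition says that if $z$ fills the sets almost exactly and is not too far from $r$, then it lives on elements of small overlap. In Section 4, $z$ will be the dual solution of the program $\Phi$.

\begin{proposition}\label{tight}
If $\E D\le gX/L$ and $\E K\le agX$, then
\[
\E\sum_{u\in R}z_u\,m_u(t^*,\delta)=O(g^3/b)\,X .
\]
\end{proposition}

\begin{proof}
We apply Young's inequality $zY\le z\ln(z/r)-z+re^Y$ with $r=ar_u$. Together with (\ref{plant}), it shows for any random variables $Y_u$ that
\begin{equation}\label{transfer}
\max_u\E_ue^{Y_u}=O(1)\quad\Longrightarrow\quad\E\sum_{u\in R}z_uY_u\le O(g^2)X .
\end{equation}
Let $I=\lfloor b/(20g)\rfloor$. For $0\le i\le I$, put
\[
\ell_i=\lceil\sqrt n\,\rceil\,b^{6i},\qquad s_i=t^*-\ell_i,\qquad\delta_i=\frac1{b^5\ell_i}.
\]
As $b^{6I}\le(en)^{0.3}$, we have $s_I\ge0$. Also $\delta_i\le\delta$, and $s_i-1/\delta_i\ge s_{i+1}$ for $i<I$.

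\medskip\noindent\textbf{Step 1 - The overlap is small at some time $s_i$.}
Fix a set $S$ and $u\in S$. Let $i<I$, $v\in S\cap N_u(\delta_i)$ and $h=\lceil1/y_{uv}\rceil\le1/\delta_i$. We average the inequality $w_{s_i}(v)\le w_s(v)+\sum_{s<j\le s_i}\Delta_j(v)$ over $s=s_i-h,\dots,s_i-1$. This gives
\[
w_{s_i}(v)\le\sum_{j=s_i-h+1}^{s_i}\big(y_{uv}w_{j-1}(v)+\alpha_j(v)\Delta_j(v)\big),
\]
where $\alpha_j(v)=(j-s_i+h)/h\in[0,1]$. For fixed $v$, the ranges of $j$ that belong to different $i$ are disjoint. Put $\alpha_j(v)=0$ outside these ranges.

Under $\E_u$, the mean of $\Delta_j(v)$ given the earlier rounds is
\[
\bar\Delta_j(v)=(e^{y_{uv}}-1)w_{j-1}(v)\ge y_{uv}w_{j-1}(v).
\]
For $\alpha\in[0,1]$ and $\bar\Delta\ge0$ we have $\bar\Delta+\alpha\Delta\le2\Delta+(\alpha-2)(\Delta-\bar\Delta)$. Summing over $v$ and $j$, we obtain
\begin{equation}\label{sumi}
\sum_{i<I}\frac{w_{s_i}(S\cap N_u(\delta_i))}{c_S}\le2Q_S+Z_{u,S},
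\end{equation}
where
\[
Z_{u,S}=\frac1{c_S}\sum_{j=1}^{t^*}\sum_{v\in S}(\alpha_j(v)-2)\big(\Delta_j(v)-\bar\Delta_j(v)\big).
\]
Under $\E_u$, the terms of $Z_{u,S}$ are martingale differences. Flipping $T$ in round $j$ changes the $j$-th term by at most $6w_{j-1}(S\cap T)/c_S\le6$. Proposition \ref{bern}, applied round by round, gives $\E_u\exp(Z_{u,S}/6-V_S)\le1$. By convexity and (\ref{exact}), the variables
\[
Y_u=\sum_{S\ni u}x_S\max\{0,\;Z_{u,S}/6-V_S\}
\]
satisfy $\E_ue^{Y_u}\le2$.

For $u\in S\cap R$, let $z_{u,S}=z_u\min\{1,c_S/z(S)\}$, so that $\sum_{u\in S}z_{u,S}\le c_S$. Multiply (\ref{sumi}) by $x_Sz_{u,S}$ and sum over $S$ and $u$. By Proposition \ref{qv} and (\ref{transfer}), the expectation of the right side is at most
\[
\sum_Sc_Sx_S\,\E\big(2|Q_S|+6V_S\big)+6\,\E\sum_{u\in R}z_uY_u=O(g^2)X .
\]
Each term on the left of (\ref{sumi}) lies in $[0,1]$. So replacing $z_{u,S}$ by $z_u$ adds at most $D$ for each $i$. Hence there is an index $i<I$ with
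\begin{equation}\label{start}
\E\sum_{u\in R}z_um_u(s_i,\delta_i)\le O(g^2/I)X+\E D=O(g^3/b)X .
\end{equation}

\medskip\noindent\textbf{Step 2 - The overlap does not grow after time $s_i$.}
Fix this $i$, and write $s=s_i$, $\ell=\ell_i$ and $N_u=N_u(\delta_i)$. Call $T$ \emph{large for $v$} if $c_T>b^2\ell p_v$. If $v$ is regular, the sets through $v$ that are large for $v$ have total value at most $q_v/(b^2\ell p_v)\le1/(b\ell)$. Let $x'(v)$ be the total value of the other sets through $v$, and put
\[
\Delta'_j(v)=w_{j-1}(v)\big(e^{x'(v)}\one[\text{none of these other sets is sampled in round $j$}]-1\big).
\]
These are martingale differences, and $w_{j-1}(v)+\Delta'_j(v)\ge(1-\frac1{b\ell})w_j(v)$. By (\ref{barrier}), for $A\subseteq S$ and $s\le t\le t^*$,
\begin{equation}\label{tele}
\sum_{s<j\le t}\frac{\Delta'_j(A)}{c_S}\ge\frac{w_t(A)-w_s(A)}{c_S}-\frac1b .
\end{equation}

For $A=S$, the left side of (\ref{tele}) is a martingale in $t$. It is at least $-2$, and its increments are at most 2. Let $\sigma_S$ be the first time it exceeds $b$, or $t^*$ if this never happens, and let $\varphi_S$ be its value at time $\sigma_S$. Then $\E\varphi_S=0$ and $-2\le\varphi_S\le b+2$. Markov's inequality gives $\Pr[\sigma_S<t^*]\le2/b$. Comparing $z(S)$ with $c_S$, we get
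\begin{equation}\label{test}
\begin{split}
\E\sum_Sx_Sz(S)\varphi_S&\le(b+2)\,\E D,\\
\E\sum_Sx_Sz(S)\one[\sigma_S<t^*]&\le\E D+2X/b .
\end{split}
\end{equation}

Now fix $u$. Split each $S\ni u$ into $S\cap N_u$ and $S\setminus N_u$, and apply (\ref{tele}) to the first part with $t=\sigma_S$. This yields
\begin{equation}\label{split}
m_u(t^*,\delta_i)\le m_u(s,\delta_i)+\frac1b+\sum_{S\ni u}x_S\big(\varphi_S+\one[\sigma_S<t^*]\big)-W_u,
\end{equation}
where
\[
W_u=\sum_{S\ni u}\frac{x_S}{c_S}\sum_{s<j\le\sigma_S}\Delta'_j(S\setminus N_u).
\]

It remains to bound the lower tail of $W_u$. The coefficient of $\Delta'_j(v)$ in $W_u$ is determined before round $j$ and lies in $[0,\bar y_{uv}]$. Under $\E_u$, each $\Delta'_j(v)$ has nonnegative conditional mean. Flipping $T$ changes the contribution of round $j$ by at most
\[
d_T=e\sum_v\bar y_{uv}w_{j-1}(v),
\]
where $v$ ranges over the elements of $T\setminus N_u$ for which $T$ is not large. These elements satisfy $\bar y_{uv}\le\delta_i/p_v\le1/(b^3c_T)$, so $d_T\le e/b^3$. Also $\sum_Tx_Td_T^2\le2e^2b\delta_i$ by Proposition \ref{far}. Applying Proposition \ref{bern} with $\theta=-b^2$ to each of the $\ell$ rounds gives
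\[
\E_ue^{-b^2W_u}\le\exp(2e^2b^5\delta_i\ell)=\exp(2e^2).
\]
By (\ref{transfer}), $\E\sum_uz_u(-W_u)\le O(g^2/b^2)X$.

Finally, multiply (\ref{split}) by $z_u$, sum over $u$ and take expectations. By (\ref{start}), (\ref{test}) and $\E z(R)\le2X$, the result is $O(g^3/b)X$. Since $m_u(t^*,\delta)\le m_u(t^*,\delta_i)$, the proposition follows. \qed
\end{proof}

\subsection{Analysis of Phase 2}

We now fix the outcome of Phase 1 and any speeds $\gamma\in[0,2]^{\cS}$. We show that after Phase 2 there is a fractional solution of cost $O(X)$ that covers most survivors of small overlap many times. It is used only in the analysis.

\begin{proposition}\label{tuples}
There are random variables $G_S\ge0$, determined by Phase 2, with $\E G_S\le2$ and the following property. If $u\in R$ is regular and easy, and $L\gamma(u)\ge\tau_u-1$, then
\[
\E\Big[\one[u\in R']\exp\Big(-\sum_{S\ni u}x_SG_S\Big)\Big]\le\frac2b\,e^{-L\gamma(u)}.
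\]
\end{proposition}

\begin{proof}
For each regular $v\in R$ we keep a number $\xi_v$, initially 1. If $v$ is uncovered at the start of a round, then $\xi_v$ is multiplied by 0 when a set containing $v$ is sampled, and by $e^{\gamma(v)}$ otherwise. If $v$ is already covered, $\xi_v$ stays unchanged. Thus $r_v\xi_v$ is the weight of $v$ while $v$ is uncovered, and it is frozen when trimming covers $v$. By (\ref{barrier}), the sum of $r_v\xi_v$ over the regular elements of $S\cap R$ grows by at most $(e^2-1)c_S$ per round. So it never exceeds $8Lc_S$.

Let $\cF_S$ consist of all sets $F$ of at most $M$ regular elements of $S\cap R$ such that $y_{vv'}<\delta$ for all distinct $v,v'\in F$. Put $\beta=M/8$. Let $\omega_S$ be the hard-core distribution on $\cF_S$,
\[
\omega_S(F)=\frac1{Z_S}\prod_{v\in F}\frac{\beta r_v}{c_S}.
\]
The normalizing constant satisfies $Z_S\ge1$, as $\emptyset\in\cF_S$. Write $\xi_F=\prod_{v\in F}\xi_v$, and define $G_S=\sum_F\omega_S(F)\xi_F$ at the end of Phase 2.

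In one round, the conditional expectation of $\xi_F$ is multiplied by
\[
\exp\Big(\sum_{v\in F_0}\gamma(v)-\sum_{T:\,T\cap F_0\ne\emptyset}\gamma_Tx_T\Big)\in\big[1,\,e^{M^2\delta}\big],
\]
where $F_0$ is the uncovered part of $F$. Hence $\E G_S\le e^{M^2\delta L}\le2$.

Fix $u$ as in the statement. Call $F\in\cF_S$ \emph{compatible} if $u\notin F$ and $F\cup\{u\}\in\cF_S$. Let $J_t$ be the value, after $t$ rounds of Phase 2, of
\[
\sum_{S\ni u}\frac{x_S}{c_S}\sum_{F\in\cF_S\text{ compatible}}\omega_S(F)\,\xi_F .
\]
If $u\in R'$, then at the end $r_u\xi_u=q_ue^{L\gamma(u)-L}\ge q_u/(e\lambda)$. Keeping only the terms of $G_S$ that contain $u$, we get
\begin{equation}\label{load}
\sum_{S\ni u}x_SG_S\ge\frac{\beta q_u}{e\lambda}\,J_L\qquad\text{if }u\in R'.
\end{equation}

\medskip\noindent\textbf{Step 1 - The initial value $J_0$.}
The family $\cF_S$ is closed under subsets, so a random $F$ contains a given $v$ with probability at most $\beta r_v/c_S$. Thus $|F|=M$ has probability at most $\beta/M=\frac18$, and $F$ meets $N_u(\delta)$ with probability at most
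\[
\kappa_S=\beta\,w_{t^*}(S\cap N_u(\delta))/c_S .
\]
If neither event occurs, $F$ is compatible. Since $\sum_{S\ni u}x_S\kappa_S=\beta m_u(t^*,\delta)\le\frac18$, the sets $S\ni u$ with $\kappa_S\le\frac14$ have total value at least $\frac12$. For each of them, $F$ is compatible with probability at least $\frac12$. By the Cauchy--Schwarz inequality, their values $x_S/c_S$ sum to at least $1/(4q_u)$. Hence $J_0\ge1/(8q_u)$.

\medskip\noindent\textbf{Step 2 - The fluctuation of $J_t$.}
Condition on the event that no set containing $u$ is sampled in Phase 2. It has probability $e^{-L\gamma(u)}$ and contains the event $u\in R'$. The conditioning only removes sampled sets, so $J_t$ is a submartingale.

Consider one round, with $w$ and $\xi$ as at its start. Flipping $T$ affects $\xi_F$ only if $T$ contains an uncovered element of $F$, and then by at most $e^{2M}\xi_F$. For an uncovered $v\in S$,
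\[
\sum_{F\ni v}\omega_S(F)\xi_F\le\frac{\beta w(v)}{c_S}\sum_{j<M}\frac{(8L\beta)^j}{j!}\le\frac{\beta w(v)}{c_S}(ML)^M .
\]
Compatible sets avoid $N_u(\delta)$, and $1/c_S\le b/q_u$ for $S\ni u$ because $u$ is regular. So flipping $T$ changes the next value of $J$ by at most
\[
\frac{\Gamma}{q_u}\sum_{v\in T\setminus N_u(\delta)}\bar y_{uv}w(v),\qquad\Gamma=bM(e^2ML)^M .
\]
Here $\ln\Gamma=O(Mg)=o(b)$, so $\Gamma=n^{o(1)}$. Each $T$ is sampled with probability at most $2x_T$. By Propositions \ref{bern} and \ref{far}, the martingale part of $J_L-J_0$ has variance at most $4Lb\delta\Gamma^2/q_u^2$. Chebyshev's inequality shows that $J_L<1/(16q_u)$ has conditional probability at most $n^{-1/2+o(1)}\le1/b$.

If $J_L\ge1/(16q_u)$, the right side of (\ref{load}) is at least $M/(128e\lambda)\ge g$. Since $e^{-g}=1/b$, the proposition follows. \qed
\end{proof}

\section{Analysis of the Algorithm TRR}

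We first bound the value of the convex program in Phase 2. We then show that this value also pays for Phase 3.

\begin{lemma}\label{prog}
$\E\min_\gamma\Phi(\gamma)\le(L-\ln\lambda+O(1))X$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an exact minimizer. For $u\in R$, put
\[
z_u=ar_u\exp\big(a(\tau_u-L\gamma(u))\big),
\]
and define $D$ and $K$ as in Section 3.2. We have $\partial\Phi/\partial\gamma_S=Lx_S(c_S-z(S))$. So $\gamma_S=0$ if $z(S)<c_S$, and $\gamma_S=2$ if $z(S)>c_S$. It follows that
\[
\sum_Sc_Sx_S\gamma_S-\sum_{u\in R}z_u\gamma(u)=\sum_Sx_S\gamma_S(c_S-z(S))=X-z(R)-D .
\]
Let $R_0$ be the set of easy elements. Substituting $L\gamma(u)=\tau_u-\frac1a\ln\frac{z_u}{ar_u}$, we obtain
\begin{equation}\label{dual}
\Phi(\gamma)=LX-LD-z(R_0)\ln\lambda-\frac Ka+r(R).
\end{equation}

If $\E\Phi(\gamma)\le(L-\ln\lambda+1)X$, we are done. Otherwise (\ref{dual}) and $\E\,r(R)\le X$ give $L\,\E D+\E K/a\le X\ln\lambda\le gX$, so Proposition \ref{tight} applies. Every element of $R\setminus R_0$ has $m_u(t^*,\delta)>1/M$. Hence
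\[
\E\,z(R\setminus R_0)=O(Mg^3/b)X=O(X/g).
\]
Since $z(R)\ge X-D$, we get $\E\,z(R_0)\ge X-O(X/g)$. As $\ln\lambda\le g$, the lemma follows from (\ref{dual}). \qed
\end{proof}

\begin{lemma}\label{finish}
Fix the outcome of Phase 1 and the speeds $\gamma$. The sets sampled in Phase 2 and the sets bought in Phase 3 have expected total cost at most $\Phi(\gamma)+6r(R)+3X$.
\end{lemma}

\begin{proof}
The sets sampled in Phase 2 cost at most $L\sum_Sc_Sx_S\gamma_S$ in expectation. Phase 3 costs at most $X+\E\Psi_{R'}(\zeta)$ for $\zeta_S=x_SG_S$, with $G_S$ from Proposition \ref{tuples}. The first sum in $\Psi_{R'}(\zeta)$ has expectation at most $2X$.

Let $s=\tau_u-L\gamma(u)$. It suffices to show that each $u\in R$ contributes at most $r_u(e^{as}+6)$ to the expectation of the second sum. The contribution is always at most $p_ue^{-L\gamma(u)}\le q_ue^{-L\gamma(u)}$.
\begin{itemize}
\item If $u$ is not easy, then $q_ue^{-L\gamma(u)}=r_ue^s\le r_u(1+e^{as})$.
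\item If $u$ is easy and $s\ge1$, then $q_ue^{-L\gamma(u)}=r_u\lambda e^s\le r_ue^{as}$.
\item If $u$ is easy and $s<1$, then $q_ue^{-L\gamma(u)}\le e\lambda r_u$. If $u$ is not regular, we gain a factor $1/b$ because $p_u<q_u/b$. If $u$ is regular, we gain a factor $2/b$ by Proposition \ref{tuples}. As $\lambda<b$, the contribution is at most $2er_u\le6r_u$. \qed
\end{itemize}
\end{proof}

\begin{proof}[Theorem \ref{main}]
The sets sampled in Phase 1 cost at most $t^*X$ in expectation. We add the bounds of Proposition \ref{trim} and Lemmas \ref{prog} and \ref{finish}, and use $\E\,r(R)\le X$. The expected total cost is at most
\[
(t^*+L-\ln\lambda+O(1))X=(\ln k-\ln b+5\ln g+O(1))X .
\]
Finally, $\ln b=\ln\ln\ln k+o(1)$ and $\ln g=\ln\ln\ln\ln k+o(1)$. \qed
\end{proof}

\section*{Appendix}

\section{Comparison with Earlier Approximation Ratios}

\begin{table}[h]
\caption{Approximation ratios for $k$-Set Cover when $k$ is large}
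\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Algorithm & Costs & Ratio\\
\hline
Greedy \cite{johnson,lovasz,chvatal} & arbitrary & $H_k$\\
Gupta, Lee and Li \cite{gll} & arbitrary & $H_k-\Omega(\log^2k/k)$\\
Duh and F\"urer \cite{duh} & unit & $H_k-0.5$\\
Levin \cite{levin} & unit & $H_k-0.5026$\\
Athanassopoulos et al.\ \cite{ack} & unit & $H_k-0.5902$\\
F\"urer and Yu \cite{fy} & unit & $H_k-0.6402+\Theta(1/k)$\\
TRR (randomized) & arbitrary & $H_k-(1-o(1))\ln\ln\ln k$\\
\hline
\end{tabular}
\end{center}
\end{table}

\section{Proofs in Section 3.1}

\begin{proof}[Proposition \ref{trim}]
The initial total weight is at most $X$ by (\ref{avg}). The first two steps of a round preserve the expected total weight. Each set bought by trimming removes more weight than it costs. \qed
\end{proof}

\begin{proof}[Proposition \ref{qv}]
Given the earlier rounds, the covariance of $\Delta_j(v)$ and $\Delta_j(v')$ is $(e^{y_{vv'}}-1)w_{j-1}(v)w_{j-1}(v')$. So the conditional variance of $\Delta_j(S)$ is at least
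\[
\sum_{v,v'\in S}y_{vv'}w_{j-1}(v)w_{j-1}(v')=\sum_Tx_Tw_{j-1}(S\cap T)^2 .
\]
This gives $\E V_S\le\E Q_S^2$.

Let $f_j=w_j(S)/c_S\in[0,1]$, so that $f_j\le f_{j-1}+\Delta_j(S)/c_S\le e$. The function $\psi(f)=2ef-f^2$ is nonnegative and increasing on $[0,e]$. Therefore
\[
\E\psi(f_j)\le\E\psi(f_{j-1})-\E\big(\Delta_j(S)/c_S\big)^2 .
\]
Summing over $j$ gives $\E Q_S^2\le\psi(1)\le6$. \qed
\end{proof}

\begin{proof}[Proposition \ref{bern}]
This is the standard martingale form of Bernstein's inequality. Reveal the sets one at a time. When $T$ is revealed, the conditional expectation of $W$ changes by a quantity of mean 0, absolute value at most $d_T$ and variance at most $\pi_Td_T^2$. Adding the variances gives the first claim. The second follows from $e^t\le1+t+t^2$ for $|t|\le1$. \qed
\end{proof}

\begin{proof}[Proposition \ref{far}]
Write $w=w_t$ and expand the square as a sum over pairs $v,v'$. At the cost of a factor 2, we keep only the pairs with $p_v\le p_{v'}$. For them, $\bar y_{uv'}\le\theta/p_{v'}\le\theta/p_v$. Summing over $v'\in T$ with (\ref{barrier}), and then over $T\ni v$, we obtain the upper bound
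\[
2\theta\sum_v\bar y_{uv}w(v)\,\frac{q_v}{p_v}.
\]
Only regular elements have positive weight, so $q_v/p_v\le b$ in every nonzero term. Finally, $\sum_v\bar y_{uv}w(v)=\sum_{S\ni u}x_Sw(S)/c_S\le1$. \qed
\end{proof}

\section{Proof of Theorem \ref{local}}

\subsection{A Local Implementation of TRR}

Here ``bounded'' means bounded by a function of $k$ and $d$. We ignore empty sets and put $\epsilon=1/\ln k$. Note that $|U|\le k\,\OPT$.

We use the following fact \cite[Theorem 3.1]{bt}. For a convex function with $\Lambda$-Lipschitz gradient on a box of diameter $B$, the error after $j$ steps of projected gradient descent is at most $\Lambda B^2/(2j)$. We apply it to $\Phi$, to $\Psi_{R'}$ on $[0,\ln k]^{\cS}$, and to
\[
\Theta(x)=\sum_Sx_S+\frac{2k}{\epsilon^2}\sum_u\max\Big\{0,\,1-\sum_{S\ni u}x_S\Big\}^2\qquad\text{on }[0,1]^{\cS}.
\]
In all three cases $\Lambda$ is bounded, $B^2$ is a bounded multiple of $|U|$, and a step only exchanges data between intersecting sets. So a bounded number of local steps reduces the error to $\epsilon\,\OPT$.

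If $\Theta(x)\le(1+\epsilon)\OPT$, then by the Cauchy--Schwarz inequality the deficits of the elements sum to at most $\epsilon\,\OPT$. Adding each deficit to one set gives a fractional cover of cost $X\le(1+2\epsilon)\OPT$. We use it in place of the LP optimum. It satisfies $X\ge\OPT/\rho_k\ge\epsilon\,\OPT$ by Theorem \ref{main}, so the other two programs are solved accurately enough.

Apart from trimming, all remaining steps are local. In each trim we inspect the sets in the order of fresh random labels, as in \cite{no}. The outcome at $S$ can depend on sets more than $j$ intersections away only if a chain of $j$ intersecting sets with decreasing labels starts at $S$. This has probability at most $B_0^j/j!$ for a bounded $B_0$. There are $n+1$ trims. So within some bounded radius, each original set can determine its decision with probability at least $1-1/(kd)$. If it cannot, we buy it.

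The output is always a cover. Its expected size is at most $(1+2\epsilon)\rho_k\OPT+\OPT=(\rho_k+O(1))\OPT$.

\subsection{Tight Example for Local Algorithms}

It suffices to take $d=\lceil\ln^2k\rceil$. Let $t=\ln k-\ln\ln\ln k-7$, and suppose that a local algorithm has ratio at most $t-1$. We keep $k$ fixed and let an even integer $N$ tend to infinity.

\medskip\noindent\textbf{Step 1 - The random instance.}
Take $dN$ sets and $kN/2$ elements. Each element picks $d$ sets independently and uniformly, and belongs to the sets it picks. A set is \emph{oversized} if it is picked more than $k$ times. Delete the elements of the oversized sets and run the algorithm on the rest. Let $C$ be its output together with the oversized sets. Then $C$ covers all elements.

Compare this with a planted instance, in which the sets are split into $d$ groups of size $N$ and the $j$-th pick is uniform in group $j$. There, one group is a cover. The expected number of oversized sets is at most $dNe^{-\Omega(k)}\le N/2$, so $\E|C|\le(t-\frac12)N$.

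In both models, the ball of any fixed radius around a set converges in distribution to the same random tree. In this tree a set has $\mathrm{Poisson}(k/2)$ children and an element has $d-1$ children. Hence $\E|C|\le tN$ in the first model for large $N$, and we work in that model from now on. By adding each set to $C$ independently with a suitable probability, we may assume $\E|C|=tN$.

The randomness consists of independent \emph{slots}: one per element (its picks and label) and one per set (its label and extra coin). Changing one slot changes $C$ in a bounded number of sets. Indeed, at most $2d$ sets become or cease to be oversized, each of them has at most $k+d$ elements, and the algorithm runs on an instance of bounded degree.

\medskip\noindent\textbf{Step 2 - Correlated copies.}
Consider two copies of the experiment that share each slot with probability $\pi$ and otherwise fill it independently. Let $f(\pi)=\E|C\setminus C'|/N$ for their outputs $C$ and $C'$. The function $f$ is continuous and $f(1)=0$. By symmetry, $f(0)=t(1-t/d)$. Put $h_0=\lceil\log_2\ln k\rceil$, so that $2h_0<f(0)$. Then there are $1>\pi_1>\dots>\pi_{h_0}>0$ with $f(\pi_h)=2h$.

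We build one copy for each leaf $i$ of a complete binary tree of height $h_0$. For each slot, independently choose $\eta\in\{0,\dots,h_0\}$ with $\Pr[\eta\ge h]=\pi_h$ for $h\ge1$. The slot gets one independent value in each subtree of height $\eta$. If the lowest common ancestor of two leaves $i,i'$ has height $h$, their copies share the slot with probability $\pi_h$.

By the bounded differences inequality, with probability tending to 1 the outputs satisfy
\begin{equation}\label{shape}
\big||C_i|-tN\big|\le\frac N{10},\qquad\big||C_i\setminus C_{i'}|-2hN\big|\le\frac N{10}
\end{equation}
for all $i\ne i'$. Moreover, each $C_i$ covers the elements of its own copy. We show that with probability tending to 1 no such tuple $(C_i)$ exists.

\medskip\noindent\textbf{Step 3 - The union bound.}
For $1\le j\le d$, there are at most $(ed)^{jN}$ collections of at most $jN$ sets. List the leaves from left to right. The first collection has at most $(t+1)N$ sets. For $2^{h_0-h}$ pairs of consecutive leaves, the lowest common ancestor has height $h$, and then the two collections differ in at most $(4h+1)N$ sets. We have $\sum_{h\ge1}2^{-h}(4h+1)=9$, $t\le2^{h_0}$ and $\ln(ed)\le3\ln\ln k$. So the number of tuples satisfying (\ref{shape}) is at most
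\begin{equation}\label{count}
(ed)^{11\cdot2^{h_0}N}\le\exp\big(33\cdot2^{h_0}N\ln\ln k\big).
\end{equation}

Fix such a tuple and one element slot. Let $A_i$ be the event that in copy $i$ this element picks no set of $C_i$. Since $(t+1)^2\le d$,
\[
e^{-t-2}\le\Pr[A_i]=\Big(1-\frac{|C_i|}{dN}\Big)^d\le e^{-t+1}.
\]
If the copies $i$ and $i'$ do not share the slot, then $A_i$ and $A_{i'}$ are independent. If they share it, then $A_{i'}$ has probability at most $e^{-2h+0.1}$ given $A_i$, by (\ref{shape}). Hence
\[
\sum_{i'\ne i}\Pr[A_{i'}\mid A_i]\le2^{h_0}e^{-t+1}+\sum_{h\ge1}2^{h-1}e^{-2h+0.1}<\frac12 .
\]
It follows that $\Pr[\bigcup_iA_i]\ge2^{h_0-1}e^{-t-2}$. The $kN/2$ element slots are independent, and $ke^{-t}=e^7\ln\ln k$. So the probability that every $C_i$ covers its copy is at most
\[
\exp\Big(-\frac{e^5}4\cdot2^{h_0}N\ln\ln k\Big).
\]
Since $e^5/4>37$, the product of this bound and (\ref{count}) tends to 0 as $N\to\infty$. This contradicts Step 2 and completes the proof of Theorem \ref{local}. \qed

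\end{document}
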